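\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\HH{\mathcal H^2}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title[Wermer's theorem on compact complex manifolds]
{Wermer's theorem on arbitrary compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32E20, 32U15; Secondary 32C30, 32U40}
\keywords{Quasi-plurisubharmonic hull, Poletsky discs, Kolmogorov widths, pluriharmonic currents.}

\begin{document}

\begin{abstract}
We show that the quasi-plurisubharmonic hull of a real analytic curve in a compact complex manifold is obtained by attaching a complex curve of finite area, and that the extremal function is bounded on this hull. The manifold need not be projective or K\"ahler. The proof uses Poletsky discs to transfer a maximum principle from the polydisc, following Nguy\^en's approach to cross theorems. Global polynomials are replaced by an estimate for widths, which spreads from one level set of the extremal function to the next. We deduce criteria for a piece of complex curve to close up and for a loop to bound, and a theorem on positive $dd^c$-closed currents.
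\end{abstract}
\maketitle

\section{Introduction}

Throughout, $X$ is a connected compact complex manifold of dimension $n\geq2$ and $\omega$ is a Hermitian form on $X$. We do not assume that $d\omega=0$. A {\it complex curve} in an open set $D\subset X$ is a closed analytic subset of $D$ which is empty or of pure dimension one.

We study the following question.

\medskip
\noindent{\bf PROBLEM.} {\it Let $\gamma\subset X$ be a finite disjoint union of real analytic simple closed curves. Let $\widehat\gamma$ be the set of points $x$ for which there is a constant $C_x$ such that
\[
u(x)\leq \max_\gamma u+C_x\qquad\text{for every $\omega$-plurisubharmonic function $u$ on $X$.}
\]
\begin{itemize}
\item Is $\widehat\gamma\setminus\gamma$ a complex curve in $X\setminus\gamma$?
\item Is $\gamma$ {\rm stable}, that is, can $C_x$ be chosen independently of $x\in\widehat\gamma$?
\end{itemize}}
\medskip

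The earlier work falls into three settings: affine, projective and non-algebraic.

The model is Wermer's theorem \cite{we1} of 1958. The polynomial hull of a real analytic closed curve in $\C^n$ is obtained by attaching a complex curve. Bishop \cite{bi} and Stolzenberg \cite{st} gave new proofs and extensions. Later, Alexander and Wermer \cite{aw} used the theorem to describe boundaries of positive holomorphic chains. In a related direction, Sadullaev \cite{sa} showed that local boundedness of the extremal function on a piece of analytic set forces it to be algebraic.

In 2006 Harvey and Lawson \cite{hl1} introduced the projective hull, which is the set $\widehat\gamma$ for $X=\P^n$. In that case, positive answers to our two questions are Conjecture 1.1 of \cite{hlw} and Conjecture A of \cite{hl2}. It was shown in \cite{hl1} that $\widehat\gamma$ has Hausdorff dimension at most $2$. Harvey, Lawson and Wermer \cite{hlw} proved that $\widehat\gamma\setminus\gamma$ is analytic when $\gamma\subset\P^n$ is stable. Projective hulls were described by discs in \cite{lw,drf}, and hulls of graphs were studied in \cite{aclr}. Analyticity of $\gamma$ is essential. A smooth curve can have the hull $\P^2$ (see \cite{df,hl1}), and a curve which is real analytic except at one point can have a hull which is not closed \cite{lw}.

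Harvey and Lawson also defined the hull in K\"ahler manifolds and described its points by positive currents \cite{hl1}. We know of no answer to the PROBLEM for non-projective manifolds, even for stable curves. The argument of \cite{hlw} needs polynomials of high degree and a linear projection onto $\P^1$. A general $X$ has neither, and it may contain no compact curve at all. Recent analyticity theorems of a related kind, such as those of Ou \cite{ou} and Dinh--Nguyen--Nguyen \cite{dnn}, concern projective or K\"ahler manifolds.

We answer both questions positively for every $X$. In fact, $\gamma$ may be replaced by any compact subset of a locally closed complex curve.

Our starting point is the method of Nguy\^en \cite{ng} for cross theorems on arbitrary manifolds. He chooses one Poletsky disc in each factor, solves the problem on the bidisc, and passes from local to global statements by means of level sets of extremal functions. We apply this scheme to several points of the hull which have the same first coordinate in a chart. One disc through each point gives a polydisc, and the condition on the first coordinates defines a complex curve in it. The maximum principle on that curve is our basic tool. It is used in two ways.
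\begin{itemize}
\item It carries a bound for Kolmogorov widths across the level sets of the extremal function. This replaces the global polynomials.
\item It splits these level sets into sheets on which one can integrate by parts. A single application of Stokes' theorem on $X$ then bounds the area of the hull. This replaces the global projection and the stability hypothesis.
\end{itemize}

Several ingredients have other sources. Maximum principles on products, and subharmonicity of maxima over fibres, go back to Wermer \cite{we2} and S\l odkowski \cite{sl}. Lemma \ref{bishop} is Bishop's argument \cite{bi}, as presented in \cite{hlw}. The use of Kolmogorov entropy to measure the size of a pluripolar set appears in work of Eroshkin \cite{er}. The sheets of Section 5 are finely holomorphic graphs in the sense of Fuglede \cite{fu}, and Edlund and J\"oricke \cite{ej} related such graphs to pluripolar hulls. We do not use fine function theory.

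Section 2 states the main results. Sections 3 and 4 develop the tools. A local theorem is proved in Section 5 and the global one in Section 6. Section 7 contains applications.

\section{Preliminaries and statement of the main results}

We write $dd^c=\frac i\pi\partial\bar\partial$. The open unit disc is $E$, Euclidean balls in a chart are $B(a,r)$, and $\HH$ is two-dimensional Hausdorff measure. We put $|f|_F:=\sup_F|f|$.

\subsection{The extremal function}
Let $\alpha$ be a smooth real $(1,1)$-form. A function $u$ is {\it $\alpha$-psh} if it is locally the sum of a plurisubharmonic (psh) function and a smooth function, and $dd^cu+\alpha\geq0$. For a nonempty compact set $K\subset X$ put
\[
V=V_K:=\sup\{u:\ u\text{ is $\omega$-psh on }X,\ u\leq0\text{ on }K\},
\]
\[
\widehat K:=\{V<\infty\},\qquad K_\Lambda:=\{V\leq\Lambda\}.
\]
The hull $\widehat K$ does not depend on $\omega$. Every $\omega$-psh function is a decreasing limit of smooth ones \cite{de,bk}. By the lemmas of Dini and Lindel\"of, we may therefore fix continuous $\omega$-psh functions $v_k$ such that
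\begin{equation}\label{vk}
v_k\geq0,\qquad v_k=0\ \text{on }K,\qquad v_k\nearrow V .
\end{equation}
In particular $V$ is lower semicontinuous, and each $K_\Lambda$ is compact.

\subsection{Boxes}
In a chart we write $y=(y^1,\dots,y^n)=(z,w)\in\C\times\C^{n-1}$. A {\it box} is a product $\Delta\times Q$ of a disc and a ball, with closure in the chart. Its {\it side} is $\overline\Delta\times\partial Q$, and its {\it fibres} are the sets $\{z\}\times\overline Q$ for $z\in\Delta$.

For $\xi=(z,w_1,\dots,w_m)$ put $p_j(\xi):=(z,w_j)$, and
\[
V_m:=\sum_{j=1}^mV\circ p_j,\qquad\omega_m:=\sum_{j=1}^mp_j^*\omega .
\]

\subsection{Currents and measures}
\begin{thm}\label{currents}
Let $T$ be a positive current of bidimension $(1,1)$ on a complex manifold, with $dd^cT\geq0$.
\begin{itemize}
\item[1)] {\rm(Skoda \cite{sk})} Let $\|T\|$ be the Euclidean trace measure in a chart. Then $\|T\|(B(y,r))/\pi r^2$ is nondecreasing in $r$. Its limit $\nu(T,y)$ as $r\to0$ is upper semicontinuous in $y$.
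\item[2)] {\rm(Dinh--Lawrence \cite{dl})} If $dd^cT=0$ and the support of $T$ has locally finite $\HH$-measure, then this support is a complex curve.
\item[3)] {\rm(Bassanelli \cite{ba})} If $A$ is a nonsingular complex curve, then $1_AT=h[A]$ for a subharmonic function $h\geq0$ on $A$.
\end{itemize}
\end{thm}

We use the area formula and the following facts from \cite{fe}. After deleting a null set, the domain of a Sobolev map is a countable union of sets on which the map is Lipschitz. If $\Sigma$ is countably rectifiable with finite measure and $g\geq0$ is a bounded Borel function, then the measure $g\,\HH|_\Sigma$ has density $g$ at almost every point of $\Sigma$. Finally, for a Radon measure $\mu$ and a Borel set $F$,
\begin{equation}\label{density}
\limsup_{r\to0}\frac{\mu(B(y,r))}{\pi r^2}\geq t\ \text{ on }F
\quad\Longrightarrow\quad\mu(F)\geq t\,\HH(F).
\end{equation}
For planar potential theory we refer to \cite{ra}.

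\subsection{The main results}
\begin{thmA}
Let $X$ be a compact complex manifold, $A$ a complex curve in an open set $U\subset X$, and $K$ a nonempty compact subset of $A$. Then:
\begin{itemize}
\item[1)] $\widehat K\setminus K$ is a complex curve of finite area in $X\setminus K$;
\item[2)] the closure of $(\widehat K\cap U)\setminus A$ in $U$ is a complex curve in $U$, and it is contained in $\widehat K$;
\item[3)] $V_K$ is bounded on $\widehat K$. In particular, $\widehat K$ is compact.
\end{itemize}
\end{thmA}

A real analytic simple closed curve lies in its complexification, which is an embedded annulus. So Theorem A applies to it.

\begin{corB}
Both questions of the PROBLEM have a positive answer. If $\gamma$ is connected, then exactly one of the following holds:
\begin{itemize}
\item[(a)] $\widehat\gamma=\gamma$;
\item[(b)] $d[\widehat\gamma\setminus\gamma]=\pm[\gamma]$;
\item[(c)] $\widehat\gamma$ is a compact complex curve.
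\end{itemize}
\end{corB}

\section{Holomorphic discs and a maximum principle}

In this section $K$ is any nonempty compact subset of $X$. We recall Poletsky's theorem \cite{po}.

\begin{thm}\label{poletsky}
Let $\varphi$ be a bounded upper semicontinuous function on a ball $B\subset\C^n$. Then the largest psh minorant of $\varphi$ is
\[
\mathcal P[\varphi](x):=\inf\Big\{\frac1{2\pi}\int_0^{2\pi}\varphi(f(e^{it}))\,dt:\ f\in\mathcal O(\overline E,B),\ f(0)=x\Big\}.
\]
\end{thm}

\begin{thm}\label{maxprinciple}
Let $\psi$ be $\frac12\omega_m$-psh near a point $\xi_0$. Suppose that no $p_j(\xi_0)$ lies in $K$, and that $(\psi-V_m)(\xi_0)>-\infty$. Then $\psi-V_m$ does not have a local maximum at $\xi_0$.
\end{thm}

\begin{proof}
Suppose that it does. Put $x_j:=p_j(\xi_0)$. Let $\theta_j$ be the Hermitian quadratic form in $y-x_j$ with $dd^c\theta_j=\omega(x_j)$. Choose $C\geq1$ such that
\[
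\theta_j(y)\leq\tfrac C4|y-x_j|^2,\qquad\sum_j\theta_j(p_j(\xi))\geq\tfrac1C|\xi-\xi_0|^2,
\]
and put $\epsilon:=1/(24mC^2)$.

Take $r>0$ so small that $\xi_0$ is a maximum point on $\{|\xi-\xi_0|\leq r\}$. We also require that the closures of the balls $B_j:=B(x_j,2r)$ miss $K$, and that
\begin{equation}\label{osc}
(1-\epsilon)\,dd^c\theta_j\leq\omega\leq(1+\epsilon)\,dd^c\theta_j\qquad\text{on }\overline B_j.
\end{equation}
Fix $k$, and let $M$ be a large number. We proceed in two steps.

\smallskip
\noindent{\bf Step 1:} {\it For each $j$ there are a disc $f_j\in\mathcal O(\overline E,B_j)$ and a function $h_j$, continuous on $\overline E$ and harmonic on $E$, such that
\begin{itemize}
\item[(i)] $f_j(0)=x_j$ and $h_j(0)<V(x_j)+3C\epsilon r^2$;
\item[(ii)] $h_j\geq(v_k+\theta_j)\circ f_j\geq0$ on $\overline E$;
\item[(iii)] $h_j(t)\geq M$ whenever $|t|=1$ and $|f_j(t)-x_j|\leq r$.
\end{itemize}}
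\smallskip

The function $u:=v_k+(1+\epsilon)\theta_j$ is psh on $B_j$ by \eqref{osc}. We may assume that $M\geq\sup u$. Let $\varphi:=M$ on $\overline B(x_j,r)$ and $\varphi:=u$ on the rest of $B_j$. By Theorem \ref{poletsky} and \eqref{osc}, the function
\[
\tilde v:=\mathcal P[\varphi]-(1-\epsilon)\theta_j-2C\epsilon r^2
\]
is $\omega$-psh on $B_j$. Outside $\overline B(x_j,r)$ we have $\tilde v\leq v_k$.

Hence $\max(\tilde v,v_k)$, extended by $v_k$, is $\omega$-psh on $X$ and vanishes on $K$. It is therefore at most $V$, which gives $\mathcal P[\varphi](x_j)\leq V(x_j)+2C\epsilon r^2$.

Choose a disc $f_j$ centred at $x_j$, and a continuous majorant of $\varphi\circ f_j$ on $\partial E$ whose mean is less than $V(x_j)+3C\epsilon r^2$. Let $h_j$ be the harmonic extension of this majorant. Then (i) and (iii) hold, and (ii) holds because $u\circ f_j$ is subharmonic.

\smallskip
\noindent{\bf Step 2:} {\it Passage to the polydisc.}
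\smallskip

Write $f_j=(f_j',f_j'')$ in the coordinates $(z,w)$. For $t\in\overline E^m$ put
\[
\Theta(t):=(f_1'(t_1),f_1''(t_1),\dots,f_m''(t_m)).
\]
Consider the set
\[
\mathcal C:=\{t\in E^m:\ f_1'(t_1)=\dots=f_m'(t_m),\ |\Theta(t)-\xi_0|<r\}.
\]
It is a locally closed analytic set containing $0$. It has positive dimension at each of its points, since it is defined by $m-1$ equations. On $\overline{\mathcal C}$ we have $p_j(\Theta(t))=f_j(t_j)$. By \eqref{osc}, the function
\[
s(t):=\Big(\psi+\frac34\sum_j\theta_j\circ p_j\Big)(\Theta(t))-\sum_jh_j(t_j)
\]
is psh on $\mathcal C$. It is upper semicontinuous on $\overline{\mathcal C}$. So $s(0)\leq s(t)$ for some $t\in\overline{\mathcal C}\setminus\mathcal C$.

By (i), $s(0)>(\psi-V_m)(\xi_0)-r^2/8C$, and this bound does not involve $M$. If $M$ is large, (ii) and (iii) then exclude $|t_j|=1$ for every $j$. Thus $|\Theta(t)-\xi_0|=r$, and (ii) gives
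\[
(\psi-V_m)(\xi_0)-\frac{r^2}{8C}\leq\max_{|\xi-\xi_0|=r}\Big(\psi-\sum_jv_k\circ p_j\Big)-\frac{r^2}{4C}.
\]
As $k\to\infty$, the maximum on the right decreases to the maximum of $\psi-V_m$ on the sphere. This is at most $(\psi-V_m)(\xi_0)$, a contradiction.
\end{proof}

\begin{cor}\label{fibremax}
Let $\Delta\times Q$ be a box and let $\psi$ be $\frac12\omega_m$-psh near $\Delta\times\overline Q^m$. Assume that $\psi(\xi)=-\infty$ whenever some $p_j(\xi)$ lies in $K$. Let $\beta$ be subharmonic on $\Delta$, with $\psi-V_m\leq\beta(z)$ on $\Delta\times\partial(Q^m)$. Then
\[
z\longmapsto\max\Big\{\beta(z),\ \max_{\overline Q^m}(\psi-V_m)(z,\cdot)\Big\}
\]
is subharmonic on $\Delta$.
\end{cor}

\begin{proof}
The function is upper semicontinuous by compactness. Let $q$ be a harmonic polynomial which majorizes it on the boundary of a disc $\Delta'\Subset\Delta$. Then $\beta\leq q$ on $\overline{\Delta'}$. So $\psi-q-V_m\leq0$ on the boundary of $\Delta'\times Q^m$. By Theorem \ref{maxprinciple}, the same holds in the interior.
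\end{proof}

\section{Narrow sets and a two-constant argument}

\begin{defi}
Let $F$ be a compact subset of an open set $D\subset X$. The pair $(F,D)$ is {\rm narrow} if there is a constant $C$ with the following property. For every integer $k\geq1$ there is a linear subspace $H_k\subset H^\infty(D)$, of codimension at most $Ck$, such that
\[
|f|_F\leq e^{-k}|f|_D,\qquad f\in H_k.
\]
A compact set $F\subset X$ is {\rm narrow} if $(F\cap L,D)$ is narrow for every open $D\subset X$ and every compact $L\subset D$.
\end{defi}

Closed subsets and finite unions of narrow sets are narrow.

\begin{lem}\label{local}
\begin{itemize}
\item[1)] A compact subset of a complex curve is narrow.
\item[2)] Let $B$ be a ball in a chart and $F\subset B$ a compact set. If the pair $(F,B)$ is narrow, then $F$ is narrow.
\end{itemize}
\end{lem}

\begin{proof}
Let $L\subset D$ be as in the definition.

1) Cover $F\cap L$ by finitely many sets $\phi_i(\{|t|\leq1/e\})$, where $\phi_i:E\to D$ is holomorphic. Let $H_k$ consist of the $f$ for which every $f\circ\phi_i$ vanishes to order $k$ at $0$. Now apply the Schwarz lemma.

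2) It suffices to treat $F\cap\overline B(a,r)$, where $B(a,3r)\subset D\cap B$. Let $|f|_D\leq1$, and let $J_kf$ be the Taylor polynomial of $f$ at $a$ of degree $2k-1$. By the Cauchy inequalities there is an integer $C_1$, independent of $f$ and $k$, such that
\[
|f-J_kf|_{\overline B(a,r)}\leq\tfrac32\,9^{-k},\qquad|J_kf|_B\leq e^{C_1k}.
\]
Require that $J_kf$ belong to the subspace $H_{(C_1+4)k}$ of the pair $(F,B)$. This is a linear condition of codimension $O(k)$. It implies $|f|\leq\frac329^{-k}+e^{-4k}\leq e^{-k}$ on $F\cap\overline B(a,r)$.
\end{proof}

\begin{prop}\label{spread}
If $K$ is narrow, then every $K_\Lambda$ is narrow.
\end{prop}

\begin{proof}
Choose finitely many charts containing $\overline B(0,3)$ whose unit balls cover $X$. Choose $\delta>0$ such that $2\delta\,dd^c|y|^2\leq\frac12\omega$ on each $\overline B(0,3)$.

The set $F:=K\cup K_\Lambda$ equals $K$, and so is narrow, for $\Lambda=-\delta$. By induction, it suffices to show that $K_{\Lambda+\delta}$ is narrow whenever $\Lambda\geq-\delta$ and $F$ is narrow. Put $M:=\Lambda+2\delta\geq\delta$.

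Work in one of the charts. Let $f$ be holomorphic on $B(0,3)$ with $|f|\leq1$, and suppose that $|f|\leq e^{-k}$ on $F\cap\overline B(0,2)$. We claim that
\begin{equation}\label{twoconst}
|f(x)|\leq e^{-k\delta/M},\qquad x\in K_{\Lambda+\delta}\cap\overline B(0,1).
\end{equation}
We may assume that $f(x)\neq0$. Put
\[
\psi(y):=\frac Mk\log|f(y)|-2\delta|y-x|^2 .
\]
By Theorem \ref{maxprinciple} with $m=1$, the maximum of $\psi-V$ on $\overline B(x,1)$ is attained on $K$ or on the boundary sphere. At points of $F$ we have $\psi-V\leq-M$. At the other points of the sphere, $\psi-V\leq-2\delta-\Lambda=-M$. Therefore
\[
\frac Mk\log|f(x)|\leq V(x)-M\leq-\delta,
\]
which is \eqref{twoconst}.

Hence the pair $(K_{\Lambda+\delta}\cap\overline B(0,1),B(0,3))$ is narrow. Lemma \ref{local} completes the proof.
\end{proof}

\begin{lem}\label{bishop}
Let $F$ be a narrow compact set in a chart, and let $\ell$ be a holomorphic function near $F$. Then $N(z):=\#(F\cap\ell^{-1}(z))$ is integrable on $\C$.
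\end{lem}

\begin{proof}
Choose a neighbourhood $D$ of $F$ on which $|\ell|$ and all $|y^i|$ are at most some $R\geq1$. Let $C$ and $H_k$ be given by the pair $(F,D)$. Fix $i$ and an integer $s\geq1$. Let $Z_s$ be the set of $z$ for which $y^i$ takes more than $s$ values on $F\cap\ell^{-1}(z)$. This is an $F_\sigma$ subset of $\{|z|\leq R\}$.

For large $d$ put $k:=\lfloor ds/C\rfloor$. By counting dimensions, there is a nonzero polynomial
\[
P(z,t)=\sum_{j=0}^sa_j(z)t^j,\qquad\deg a_j\leq d,
\]
with $P(\ell,y^i)\in H_k$. Normalize it so that its largest coefficient has modulus $1$. Then
\[
|P(\ell,y^i)|_F\leq(d+1)(s+1)R^{d+s}e^{-k}.
\]
One of the $a_j$, which we call $a^{(d)}$, satisfies $|a^{(d)}|_{E}\geq1$. Lagrange interpolation in $t$ gives
\[
\limsup_{d\to\infty}|a^{(d)}(z)|^{1/d}\leq Re^{-s/C},\qquad z\in Z_s.
\]

Let $\alpha_l$ be the roots of $a^{(d)}$. By the inequality between the arithmetic and geometric means,
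\[
|a^{(d)}(z)|^{-1/d}\leq\prod_l\Big(\frac{1+|\alpha_l|}{|z-\alpha_l|}\Big)^{1/d}\leq1+\frac1d\sum_l\frac{1+|\alpha_l|}{|z-\alpha_l|}.
\]
The integral of the right side over $\{|z|\leq R\}$ is bounded by a constant depending only on $R$. By Fatou's lemma, $Z_s$ has area $O(e^{-s/C})$.

If $N(z)>s^n$, then $z\in Z_s$ for some $i$. So $\{N>s^n\}$ has area $O(e^{-s/C})$, and the lemma follows.
\end{proof}

\begin{lem}\label{boxes}
Let $F$ be narrow, and take a chart centred at a point $x$. For almost every linear form $\ell$, in linear coordinates with $z=\ell$, there are arbitrarily small boxes centred at $x$ whose sides miss $F$.
\end{lem}

\begin{proof}
We may assume that $F$ lies in the chart. For a linear form $\ell'$, apply Lemma \ref{bishop} to $\ell'/y^i$ on compact subsets of $F\cap\{y^i\neq0\}$. For almost every $\tau\in\C$, the set $F\cap\{\ell'=\tau y^i\}\cap\{y^i\neq0\}$ is countable. By Fubini's theorem, $F\cap\ker\ell$ is countable for almost every $\ell$. Choose a small ball $Q\subset\ker\ell$ whose boundary misses $F$, and then a small disc $\Delta$.
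\end{proof}

\section{A local version of Theorem A}

In this section $K$ is narrow, $D\subset X$ is open, and $Z$ is a complex curve in $D$ which contains $K\cap D$. Fix $\Lambda>0$ and put
\[
g:=(\Lambda-V)^+,\qquad\Sigma:=\{y\in D\setminus Z:\ V(y)<\Lambda\}.
\]

\begin{thm}\label{localthm}
The set $\Sigma$ is countably rectifiable and has locally finite $\HH$-measure in $D$. Almost all of its tangent planes are complex lines. The positive current $S:=g[\Sigma]$ satisfies
\begin{equation}\label{main}
dd^cS\geq\tfrac18\,\omega\wedge[\Sigma]\qquad\text{on }D.
\end{equation}
Moreover, in every chart, $\nu(S,y)\geq g(y)$ for all $y\in\Sigma$.
\end{thm}

Fix $x\in D$ and put $b:=2\Lambda+3$. By Section 4, there is a box $\Delta\times Q\Subset D$ centred at $x$ whose side misses $K_{b+1}\cup Z$. We take it so small that $\operatorname{diam}Q\leq1$ and that, near its closure, $Z=\{\lambda=-\infty\}$ for a psh function $\lambda\leq0$. Such a $\lambda$ is obtained from local equations of $Z$. Put
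\[
\psi_m:=\sum_{j}\lambda\circ p_j+\sum_{i<j}\log|w_i-w_j|.
\]
Each term is psh and nonpositive. The sum is finite exactly when the points $p_j(\xi)$ are distinct and lie outside $Z$.

\subsection{Counting and separating the sheets}
\begin{lem}\label{count}
After shrinking $\Delta$, the number of points of $K_b\setminus Z$ in a fibre is bounded by a constant $N$.
\end{lem}

\begin{proof}
For $\epsilon>0$ put $T_{0,\epsilon}:=0$ and
\[
T_{m,\epsilon}(z):=\max\Big\{T_{m-1,\epsilon}(z),\ \max_{\overline Q^m}\big(m(b+1)+\epsilon\psi_m-V_m\big)(z,\cdot)\Big\}.
\]
If $w_j\in\partial Q$, then $V(z,w_j)>b+1$. Deleting $w_j$ shows that the expression in parentheses is then at most $T_{m-1,\epsilon}(z)$. By Corollary \ref{fibremax} and induction, every $T_{m,\epsilon}$ is subharmonic. Moreover,
\[
\sup_{m,\epsilon}T_{m,\epsilon}(z)=\sum_{w\in Q,\ (z,w)\notin Z}\big(b+1-V(z,w)\big)^+ .
\]
The right side is integrable, by Proposition \ref{spread} and Lemma \ref{bishop}. The submean inequality shows that it is locally bounded on $\Delta$. Each point of $K_b\setminus Z$ contributes at least $1$ to the sum.
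\end{proof}

Each fibre meets $Z$ in a compact analytic subset of $Q$, hence in a finite set. So $K_b$ has finite fibres. Consequently every point of the box lies in arbitrarily small boxes, in the same coordinates, whose sides miss $K_b$.

Call a point $y\in K_{\Lambda+1}\cap(\Delta\times Q)$ {\it simple} if it has a neighbourhood $O$ with one of the following properties:
\begin{itemize}
\item $y\in Z$ and $K_{\Lambda+1}\cap O\subset Z$;
\item $O\cap Z=\varnothing$, and each fibre contains at most one point of $K_{\Lambda+1}\cap O$.
\end{itemize}

\begin{lem}\label{split}
The projection $P\subset\Delta$ of the set of non-simple points is closed and polar.
\end{lem}

\begin{proof}
The simple points form a relatively open subset of $K_{\Lambda+1}$, and $K_{\Lambda+1}$ misses the side. So $P$ is closed.

Consider the countably many sub-boxes $\Delta'\times Q'$, with rational centres and radii, whose sides miss $K_b$. For such a box and $m=1,2$, put
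\[
\sigma_m(z):=\sup\Big\{\big(b-V_m(z,w_1,\dots,w_m)\big)^+:\ w_j\in\overline{Q'},\ \psi_m>-\infty\Big\},
\]
with $\sup\varnothing=0$. This is the increasing limit, as $\epsilon\searrow0$, of the functions
\[
\max\Big\{0,\ \max_{\overline{Q'}^{\,m}}(b+\epsilon\psi_m-V_m)(z,\cdot)\Big\},
\]
which are subharmonic by Corollary \ref{fibremax}. By Cartan's theorem, $\sigma_m$ equals its upper regularization outside a polar set. Let $P_0$ be the union of all these polar sets.

Let $y=(z_0,w_0)\in K_{\Lambda+1}$ with $z_0\notin P_0$. Choose one of our sub-boxes around $y$ whose fibre over $z_0$ meets $K_b$ only at $y$. Put $m=1$ if $y\in Z$, and $m=2$ otherwise. Then $\sigma_m(z_0)=0$, so $\sigma_m<1$ near $z_0$. Since $b-2(\Lambda+1)=1$, the point $y$ is simple. Thus $P\subset P_0$.
\end{proof}

\subsection{A dichotomy along complex curves}
\begin{prop}\label{dichotomy}
Let $Y$ be a complex curve in an open subset of $X\setminus K$, and let $\rho:R\to Y$ be its normalization. On each component of $R$, the function $V\circ\rho$ is either locally bounded or infinite almost everywhere.
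\end{prop}

We call such a component {\it finite} or {\it infinite} accordingly.

\begin{proof}
Apply the preceding construction with $Z=Y$, at a regular point $x$ of $Y$. By Lemma \ref{boxes}, we may choose the box so that $Y$ is the graph $\phi(z)=(z,a(z))$ of a holomorphic map on $\Delta$.

Let $z_0\notin P$. If $\phi(z_0)\notin K_{\Lambda+1}$, then $g\circ\phi=0$ near $z_0$. Otherwise $\phi(z_0)$ is simple. Then, near $z_0$, the function $g\circ\phi$ is the maximum of $g$ over the fibres of a small box whose side misses $K_b$. It is subharmonic by Corollary \ref{fibremax}.

Since $g$ is bounded, the closed polar set $P$ is removable. Hence, over the regular part of $Y$, the function $\min(V,\Lambda)$ agrees almost everywhere with a superharmonic function. Let $\Lambda\to\infty$. On each component of the regular part, $V$ is either infinite almost everywhere or locally integrable.

Consider the second case. The functions $v_k\circ\rho$ become subharmonic after adding a local potential of $\rho^*\omega$. The submean inequality bounds them locally uniformly over the regular part. The maximum principle extends this bound to the remaining discrete set of points of $R$.
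\end{proof}

\subsection{Integration by parts on one sheet}
Let $y\notin Z$ be a simple point. Take a small box $\Delta'\times Q'$ around $y$, with closure disjoint from $Z$ and with side disjoint from $K_b$. We may assume that each fibre contains at most one point $\phi(z)$ of $K_{\Lambda+1}$. We may also assume that, on the closed box,
\[
0\leq\theta\leq1,\qquad\tfrac12\omega\leq dd^c\theta\leq2\omega
\]
for a quadratic polynomial $\theta$. Put $G(z):=\max_{\overline{Q'}}g(z,\cdot)$. In this box, $\Sigma$ is the graph of $\phi$ over the set $\{G>0\}$.

\begin{lem}\label{sheet}
There is a bounded map $\Phi=(z,W)\in W^{1,2}_{\rm loc}(\Delta',\C^n)$ which equals $\phi$ on $\{G>0\}$ and satisfies $\partial W/\partial\bar z=0$ almost everywhere on this set. For every smooth $\chi\geq0$ with compact support in the box,
\begin{equation}\label{onesheet}
\int G\,\Phi^*dd^c\chi\geq\frac18\int_{\{G>0\}}\Phi^*(\chi\,\omega).
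\end{equation}
\end{lem}

\begin{proof}
There are three steps.

\smallskip
\noindent{\bf Step 1:} {\it Construction of $\Phi$.}
\smallskip

Let $\psi$ be $\frac12\omega$-psh, with $|\psi|\leq\frac14$, over a subdisc of $\Delta'$. By Corollary \ref{fibremax}, the bounded function
\[
u_\psi(z):=\max\Big\{\tfrac12,\ \max_{\overline{Q'}}(\Lambda+1-V+\psi)(z,\cdot)\Big\}
\]
is subharmonic on that subdisc. So is $G=(u_0-1)^+$. Bounded subharmonic functions belong to $W^{1,2}_{\rm loc}$. Since $K_{\Lambda+1}$ has at most one point in each fibre,
\begin{equation}\label{upsi}
u_\psi=1+G+\psi\circ\phi\qquad\text{on }\{G>0\}.
\end{equation}
Apply this to $\psi=c\Re w^i$ and $\psi=c\Im w^i$, with $c>0$ small. On $\{G>0\}$, each coordinate $w^i\circ\phi$ is then a linear combination $W^i$ of bounded subharmonic functions. This defines $\Phi$. Each $dd^cW^i$ is a complex measure.

\smallskip
\noindent{\bf Step 2:} {\it The Cauchy--Riemann equation.}
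\smallskip

Suppose that $F\in W^{1,2}_{\rm loc}$ vanishes on $\{G>0\}$ and that $dd^cF$ is a measure. For a test function $\kappa$, mollification of $G$ gives
\[
\int\kappa G\,dd^cF=-\int d(\kappa G)\wedge d^cF=0.
\]
The last equality holds because $dF=0$ almost everywhere on $\{G>0\}$, and $d(\kappa G)=0$ almost everywhere on $\{G=0\}$. Thus the measure $dd^cF$ vanishes on $\{G>0\}$.

Take $z_0\in\Delta'$, $M\in\C$ and $\psi=\Re(M(z-z_0)w^i)$. Over a small disc about $z_0$ we have $|\psi|\leq\frac14$. Apply the last remark to $F=u_\psi-1-G-\psi\circ\Phi$. On the part of $\{G>0\}$ in this disc we get
\[
dd^cG+\Re\big(M(z-z_0)\,dd^cW^i\big)+\frac2\pi\Re\Big(M\frac{\partial W^i}{\partial\bar z}\Big)\,d\mathrm{Area}\geq0 .
\]

Almost every $z_0\in\{G>0\}$ is a Lebesgue point of $1_{\{G>0\}}\partial W^i/\partial\bar z$, and is a point where $dd^cG$ and $|dd^cW^i|$ have finite density. For such $z_0$, integrate over $\{G>0\}\cap\{|z-z_0|<r\}$, divide by $r^2$ and let $r\to0$. We find that $\Re\big(M\,\partial W^i/\partial\bar z\,(z_0)\big)$ is bounded below independently of $M$. So this derivative is zero.

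\smallskip
\noindent{\bf Step 3:} {\it Proof of \eqref{onesheet}.}
\smallskip

Let $F$ be smooth on $\Delta'\times\C^{n-1}$. Let $\zeta\in W^{1,2}\cap L^\infty$ have compact support in $\Delta'$ and vanish on $\{G=0\}$. Then
\begin{equation}\label{ibp}
\int\zeta\,\Phi^*dd^cF=-\int d\zeta\wedge\Phi^*d^cF=-\int d\zeta\wedge d^c(F\circ\Phi).
\end{equation}
The first equality follows by mollifying $W$, and the second follows from Step 2.

Suppose also that $\zeta\geq0$, and take $\psi=-\theta/4$. Since $u_\psi$ is subharmonic, $-\int d\zeta\wedge d^cu_\psi\geq0$. By \eqref{upsi} and \eqref{ibp},
\begin{equation}\label{strict}
-\int d\zeta\wedge d^cG\geq\frac14\int\zeta\,\Phi^*dd^c\theta\geq\frac18\int\zeta\,\Phi^*\omega .
\end{equation}
Extend $\chi$ by zero, put $\eta:=\chi\circ\Phi$, and take $\zeta=\eta\min(G/\epsilon,1)$. The left side of \eqref{strict} is at most $-\int\min(G/\epsilon,1)\,d\eta\wedge d^cG$, because the omitted term is nonpositive. Letting $\epsilon\to0$, we obtain
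\[
-\int d\eta\wedge d^cG\geq\frac18\int_{\{G>0\}}\Phi^*(\chi\,\omega).
\]
Finally, apply \eqref{ibp} to $F=\chi$ and $\zeta=\kappa G$, where $\kappa$ is a cut-off function equal to $1$ near the projection of the support of $\chi$. It identifies the left side above with $\int G\,\Phi^*dd^c\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{localthm}}
We work in the box $\Delta\times Q$.

\smallskip
\noindent{\bf Step 1:} {\it A rectifiable part of $\Sigma$.}
\smallskip

The part of $\Sigma$ over $\Delta\setminus P$ is covered by countably many boxes as in Lemma \ref{sheet}. Hence there is a Borel null set $P_1\supset P$ such that $\Sigma_1:=\Sigma\cap\{z\notin P_1\}$ is a countable union of Lipschitz graphs, with complex tangent lines almost everywhere.

On a complex line, the area form is the sum of the Jacobians of the coordinates $y^i$. By the area formula and Lemma \ref{bishop},
\[
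\HH(\Sigma_1)=\sum_{i=1}^n\int_\C\#\big(\Sigma_1\cap\{y^i=t\}\big)\,d\mathrm{Area}(t)<\infty .
\]
Put $S_1:=g[\Sigma_1]$. Near a point outside $K_{\Lambda+1}$, and near a simple point of $Z$, the set $\Sigma$ is empty. Lemma \ref{sheet} and a partition of unity therefore give
\begin{equation}\label{S1}
dd^cS_1\geq\tfrac18\,\omega\wedge[\Sigma_1]
\end{equation}
over $\Delta\setminus P$.

\smallskip
\noindent{\bf Step 2:} {\it Inequality \eqref{S1} holds in the whole box.}
\smallskip

Let $\chi\geq0$ be a test function in the box, and let $L$ be the projection of its support. We may assume that $P\cap L\neq\varnothing$. By Evans' theorem, the compact polar set $P\cap L$ carries a probability measure whose logarithmic potential $p$ equals $-\infty$ on it.

Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put $\kappa_j:=\vartheta(p/j)$. Then $\kappa_j$ is smooth, vanishes near $P\cap L$, and tends to $1$ elsewhere. The function $p$ is harmonic outside $P\cap L$, and its flux through each regular level set is $1$. So $\int_{\{-2j<p<-j\}}dp\wedge d^cp=j$, and therefore
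\[
\int_\C d\kappa_j\wedge d^c\kappa_j+\int_\C|dd^c\kappa_j|=O(1/j).
\]

Test \eqref{S1} with $\chi\,\kappa_j(z)$. By Lemma \ref{count}, the set $\Sigma_1$ has at most $N$ points in a fibre. So the term containing $dd^c\kappa_j$ is $O(1/j)$. The terms containing $d\kappa_j$ are $O(j^{-1/2})$, by the Cauchy--Schwarz inequality and the finiteness of $\HH(\Sigma_1)$. Letting $j\to\infty$ proves the assertion.

\smallskip
\noindent{\bf Step 3:} {\it The set $\Sigma\setminus\Sigma_1$ is negligible.}
\smallskip

By Step 2, Theorem \ref{currents}\,1) applies to $S_1$. Compute Lelong numbers in any fixed chart. We have $\nu(S_1,\cdot)=g$ on $\Sigma_1$ outside an $\HH$-null set, whose projection to $\Delta$ has zero area.

Let $y\in\Sigma$. Take an arbitrarily small box around $y$, with closure disjoint from $Z$ and side disjoint from $K_b$. The maximum of $g$ over its fibres is subharmonic. By the submean inequality, this maximum is at least $g(y)$ on a set of positive area. So the box contains a point $y'\in\Sigma_1$ with
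\[
\nu(S_1,y')=g(y')\geq g(y).
\]
By upper semicontinuity, $\nu(S_1,y)\geq g(y)>0$.

The set $\Sigma\setminus\Sigma_1$ has zero $\|S_1\|$-measure. By \eqref{density}, it has zero $\HH$-measure. Thus $S=S_1$ in the box, and all the assertions of the theorem follow. \hfill$\square$

\section{The proof of Theorem A}

By Lemma \ref{local}, the set $K$ is narrow. Let $\rho:R\to A$ be the normalization. Proposition \ref{dichotomy} applies to $A\setminus K$. Let $R'$ be the union of the finite components of $R\setminus\rho^{-1}(K)$.

We use Theorem \ref{localthm} for the two pairs
\begin{equation}\label{pairs}
(D,Z)=(X\setminus K,\varnothing)\qquad\text{and}\qquad(D,Z)=(U,A).
\end{equation}
Denote the resulting currents by $S_\Lambda$ and $S'_\Lambda$. On $U\setminus K$ we have $S_\Lambda=S'_\Lambda+(\Lambda-V)^+[A]$.

\smallskip
\noindent{\bf Step 1:} {\it The hull has finite area.}
\smallskip

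Let $\chi\in\mathcal C_0^\infty(U)$, with $0\leq\chi\leq1$ and $\chi=1$ near $K$. Since $X$ is compact, $1-\chi$ is a test function on $X\setminus K$. Hence
\[
\langle dd^cS_\Lambda,1-\chi\rangle+\langle dd^cS'_\Lambda,\chi\rangle=-\int_A(\Lambda-V)^+dd^c\chi .
\]
The form $\rho^*d^c\chi$ has compact support in $R\setminus\rho^{-1}(K)$. By Stokes' theorem, $\rho^*dd^c\chi$ has integral zero on each component of this set.

On an infinite component, $(\Lambda-V)^+=0$ almost everywhere. On the finite components we write $(\Lambda-V)^+=\Lambda-\min(V,\Lambda)$, and the constant $\Lambda$ contributes nothing. Therefore
\begin{equation}\label{flux}
\langle dd^cS_\Lambda,1-\chi\rangle+\langle dd^cS'_\Lambda,\chi\rangle=\int_{R'}\rho^*\big(\min(V,\Lambda)\,dd^c\chi\big)\leq C_\chi .
\end{equation}
The constant $C_\chi$ does not depend on $\Lambda$, because $V\circ\rho$ is locally bounded on $R'$.

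Combine \eqref{flux} with \eqref{main}, and let $\Lambda\to\infty$. We obtain
\begin{equation}\label{area}
\int_{\widehat K}(1-\chi)\,\omega+\int_{\widehat K\setminus A}\chi\,\omega\leq8C_\chi .
\end{equation}
Since $\int_A\chi\,\omega<\infty$, it follows that $\HH(\widehat K)<\infty$.

\smallskip
\noindent{\bf Step 2:} {\it Proof of 1) and 2).}
\smallskip

Let $(D,Z)$ be either pair in \eqref{pairs}, and put $Y_0:=(\widehat K\cap D)\setminus Z$. By Step 1 and dominated convergence, the corresponding currents $S_\Lambda/\Lambda$ or $S'_\Lambda/\Lambda$ converge to $T:=[Y_0]$ as $\Lambda\to\infty$.

We claim that $dd^cT=0$. Both terms on the left of \eqref{flux} are nonnegative, so each is at most $C_\chi$. We may choose $\chi$ equal to $0$ on a given compact subset of $X\setminus K$, or equal to $1$ on a given compact subset of $U$. Thus the measures $dd^cS_\Lambda$ and $dd^cS'_\Lambda$ have locally bounded masses. Dividing by $\Lambda$ proves the claim.

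Let $y\in Y_0$, and let $B(y,r)\Subset D$ be a ball in a chart. By Theorems \ref{localthm} and \ref{currents}\,1),
\[
\Lambda\,\HH(Y_0\cap B(y,r))\geq\pi r^2(\Lambda-V(y))
\]
for all large $\Lambda$. So $\|T\|(B(y,r))\geq\pi r^2$. This inequality extends to every $y$ in the closure $Y$ of $Y_0$ in $D$. Hence $Y$ is the support of $T$, and by \eqref{density} it has locally finite $\HH$-measure. By Theorem \ref{currents}\,2), $Y$ is a complex curve in $D$.

Every irreducible component of $Y$ meets $Y_0$ in a set of positive area. So it is not contained in $Z$, and it meets $K$ in a discrete set. Removing this set leaves its normalization connected. By Proposition \ref{dichotomy}, $V$ is locally bounded on the normalization outside a discrete set. The maximum principle for the functions $v_k$ extends the bound across that set.

Thus $V$ is locally bounded on $Y$, and in particular $Y\subset\widehat K$. The first pair in \eqref{pairs} now gives 1), and the second gives 2). We denote the curve in 2) by $Y'$.

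\smallskip
\noindent{\bf Step 3:} {\it Proof of 3).}
\smallskip

Choose an open neighbourhood $U_0\Subset U$ of $K$. We take it so small that every compact component of $R$ contained in $\rho^{-1}(\overline U_0)$ is contained in $\rho^{-1}(K)$. By Step 2, $V$ is bounded on the compact sets $\widehat K\setminus U_0$ and $Y'\cap\overline U_0$. It vanishes on $K$.

Consider any other point of $\widehat K$. Near that point, $\widehat K$ is a complex curve contained in $A$. So the point lies in $\rho(\Omega)$, where $\Omega:=R'\cap\rho^{-1}(U_0)$.

The set $\Omega$ is relatively compact in $R$, and $\rho(\partial\Omega)\subset K\cup(\widehat K\setminus U_0)$. Hence the functions $v_k\circ\rho$ are uniformly bounded on $\partial\Omega$. The compact set $\overline\Omega$ contains no component of $R$, so $\rho^*\omega$ has a smooth potential near it. By the maximum principle, the $v_k\circ\rho$ are uniformly bounded on $\Omega$.

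Therefore $V$ is bounded on $\widehat K$, and $\widehat K=K_\Lambda$ for large $\Lambda$. This completes the proof of Theorem A. \hfill$\square$

\medskip
We record two extreme cases.

\begin{lem}\label{extreme}
\begin{itemize}
\item[1)] If all components of $R\setminus\rho^{-1}(K)$ are infinite, then $\widehat K=K$.
\item[2)] If all of them are finite, then $\widehat K$ is a compact complex curve containing $A$.
\end{itemize}
\end{lem}

\begin{proof}
In case 1) we may take $C_\chi=0$ in \eqref{area} for every $\chi$. So the complex curve $\widehat K\setminus K$ has zero area, and is empty. In case 2) we have $\widehat K\cap U=A\cup Y'$. Thus $\widehat K$ is analytic near $K$ as well as outside $K$.
\end{proof}

\begin{proof}[Proof of Corollary B]
The first assertion is contained in Theorem A. Let $\gamma$ be connected, and let $A$ be an annulus complexifying it. Then $A\setminus\gamma$ has two components $A^+$ and $A^-$, which we call its {\it halves}.

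If neither half is finite, Lemma \ref{extreme} gives (a). If both are finite, it gives (c). Suppose that exactly one, say $A^+$, is finite. Then $[\widehat\gamma\setminus\gamma]=[A^+]+[Y']$ in $U$. The current of integration over a complex curve is closed, so (b) follows. The three cases clearly exclude each other.
\end{proof}

\section{Applications}

\subsection{When a piece of curve closes up}
The following is a version for curves of Sadullaev's criterion \cite{sa}, valid on every compact complex manifold. Finiteness at a single point is enough.

\begin{thm}\label{closing}
Let $A$ be a connected nonsingular complex curve in an open subset of $X$, and let $K\subset A$ be a closed coordinate disc. The following are equivalent:
\begin{itemize}
\item[(i)] $A$ is contained in a compact complex curve;
\item[(ii)] $V_K$ is bounded on $A$;
\item[(iii)] $V_K(x)<\infty$ for some $x\in X\setminus K$.
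\end{itemize}
\end{thm}

\begin{proof}
Assume (i), and normalize the irreducible compact curve containing $A$. After removing a point over the interior of $K$, the pull-back of $\omega$ has a smooth potential. The maximum principle outside the interior of the disc gives (ii). Clearly (ii) implies (iii). Since $A\setminus K$ is connected, Lemma \ref{extreme} shows that (iii) implies (i).
\end{proof}

\subsection{Pluriharmonic currents}
Let $\gamma$ be a real analytic simple closed curve, $A\subset U$ an annulus complexifying it, and $A^\pm$ the two halves. We take $K=\gamma$.

\begin{lem}\label{energy}
Let $T$ be a positive current of bidimension $(1,1)$ on $X$, with $dd^cT=0$ outside $\gamma$. Suppose that $T\geq h[A^+]$ in $U$, where $h\geq0$ is subharmonic on $A$ and $\int_\gamma h\,ds>0$. Then $A^+$ is finite.
\end{lem}

\begin{proof}
By regularization, there are smooth $\omega$-psh functions $u_k$ with $|u_k-v_k|\leq1$. Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Let $\Psi$ vanish on $(-\infty,2]$ and satisfy $\Psi''=(\vartheta')^2$. Then $0\leq\Psi'\leq c$ for a constant $c$.

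Put $\eta_k:=\vartheta(u_k)$. Both $\eta_k$ and $\Psi(u_k)$ vanish near $\gamma$, and
\[
dd^c\Psi(u_k)\geq d\eta_k\wedge d^c\eta_k-c\,\omega .
\]
Since $\langle T,dd^c\Psi(u_k)\rangle=0$, we get
\[
\int_{A^+}h\,d\eta_k\wedge d^c\eta_k\leq c\,\langle T,\omega\rangle .
\]
Near $\gamma$, the function $h$ is bounded and belongs to $W^{1,2}$. So the functions $h\eta_k$ are bounded in $W^{1,2}$ on a collar of $\gamma$ in $A^+$, and they have zero trace on $\gamma$.

If $A^+$ were infinite, they would converge to $h$ almost everywhere, and hence weakly in $W^{1,2}$. Then $h$ would have zero trace on $\gamma$. But mollification shows that this trace is $h|_\gamma$, a contradiction.
\end{proof}

The next result is a part of Siu's decomposition for $dd^c$-closed currents (compare \cite{dnn}), with no projective or K\"ahler hypothesis.

\begin{thm}
Let $T$ be a positive $dd^c$-closed current of bidimension $(1,1)$ on $X$. Let $Y$ be an irreducible complex curve in an open subset of $X$. If $T$ gives positive mass to $Y$, then $Y$ is contained in a compact complex curve.
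\end{thm}

\begin{proof}
By Theorem \ref{currents}\,1), $T$ has no atoms, so it charges the regular part of $Y$. By Theorem \ref{currents}\,3), its restriction to that part is $h[Y]$, with $h\geq0$ subharmonic and not almost everywhere zero. Choose a circle $\gamma$ in a coordinate disc of $Y$ with $\int_\gamma h\,ds>0$.

By Lemma \ref{energy}, both halves of an annulus around $\gamma$ are finite. By Lemma \ref{extreme}, the annulus lies in a compact complex curve. Since $Y$ is irreducible, so does $Y$.
\end{proof}

\subsection{Boundaries of complex curves}
Our last application is a criterion of Alexander--Wermer type \cite{aw}. The condition below, and the use of the Hahn--Banach theorem, come from Harvey and Lawson \cite{hl2}, who considered stable curves in projective manifolds.

\begin{thm}
Let $\gamma\subset X$ be an oriented real analytic simple closed curve which is not contained in a compact complex curve. Then $\gamma$ bounds a positive holomorphic $1$-chain of finite mass if and only if
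\begin{equation}\label{link}
\inf\Big\{\int_\gamma d^cu:\ u\text{ smooth and $\omega$-psh on }X\Big\}>-\infty .
\end{equation}
In that case $d[\widehat\gamma\setminus\gamma]=[\gamma]$.
\end{thm}

\begin{proof}
If $dT=[\gamma]$ with $T$ positive, then $\int_\gamma d^cu=\langle T,dd^cu\rangle\geq-\langle T,\omega\rangle$. This gives \eqref{link}.

Conversely, let $-M$ be the infimum in \eqref{link}. On continuous real $(1,1)$-forms consider the sublinear functional
\[
q(\alpha):=M\inf\{t\geq0:\ \alpha\leq t\omega\}.
\]
The linear functional $dd^cu\mapsto\int_\gamma d^cu$, for smooth $u$, is well defined because pluriharmonic functions on $X$ are constant. It is bounded by $q$: if $dd^cu\leq t\omega$ with $t>0$, then $-u/t$ is $\omega$-psh. The Hahn--Banach theorem gives an extension $T\leq q$. This is a positive current of bidimension $(1,1)$, and
\[
\langle T,dd^cu\rangle=\int_\gamma d^cu\qquad\text{for all smooth }u.
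\]

Label the halves so that $d[A^+]=[\gamma]$ in $U$. Then $T+[A^-]$ is positive and $dd^c$-closed in $U$. By Theorem \ref{currents}\,3), its restriction to $A$ is $h[A]$ with $h$ subharmonic. We have $h\geq1$ almost everywhere on $A^-$, so $h\geq1$ on $\gamma$ by upper semicontinuity. Also $T\geq h[A^+]$.

By Lemma \ref{energy}, $A^+$ is finite. By Lemma \ref{extreme} and the hypothesis on $\gamma$, the half $A^-$ is infinite. The proof of Corollary B now gives $d[\widehat\gamma\setminus\gamma]=[\gamma]$.
\end{proof}

\medskip
\noindent{\bf Concluding remarks.}
The hypothesis on $\gamma$ in the last theorem cannot be dropped. Let $C$ be an elliptic curve and $X=C\times C$. A non-separating real analytic circle in one factor satisfies \eqref{link}, but it is not homologous to zero in $X$.

Our arguments are confined to complex dimension one of the attached varieties. We do not treat cycles of higher odd dimension, nor do we prove the full analyticity of the Lelong level sets of $dd^c$-closed currents on non-K\"ahler manifolds.

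\end{document}
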